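\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand\R{\mathbb{R}}
\renewcommand{\div}{\operatorname{div}}
\newcommand\cO{\mathcal{O}}
\newcommand\cR{\mathcal{R}}
\newcommand\cE{\mathcal{E}}
\newcommand\cF{\mathcal{F}}
\newcommand\cD{\mathcal{D}}
\newcommand\ep{\varepsilon}
\newcommand\br{\bar\rho}
\newcommand\bu{\bar u}

\begin{document}

\title{Growth and evaporation of droplets for the compressible fluid model of Korteweg type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the large-time behavior of a spherically symmetric liquid droplet in a slightly supersaturated vapor. The fluid obeys the three-dimensional Navier-Stokes-Korteweg system with constant coefficients and a pressure of van der Waals type. We prove that Kelvin's radius $R_c$ is the dynamical threshold and that the radius follows the law $\dot R=s(1-R_c/R)$ of classical nucleation theory. Smaller droplets shrink to a negligible volume and never recover. Larger droplets grow forever, and the flow converges at an algebraic rate to a self-similar Euler flow with a subsonic condensation front. The proof combines a modulated relative energy with a local energy decay estimate at the interface, and it allows perturbations of large energy.
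\end{abstract}

\section{Introduction}
The Navier-Stokes-Korteweg system describes a liquid and its vapor as a single compressible fluid, whose density varies steeply across a thin layer. It goes back to van der Waals and Korteweg, and its modern form is due to Dunn and Serrin \cite{DS}. With constant coefficients, and in units for which the capillarity coefficient is one, the isothermal model is
\begin{equation}\label{NSK}
\left\{\begin{array}{l}
\partial_t\rho+\div(\rho u)=0,\\[1mm]
\partial_t(\rho u)+\div(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+(\mu+\lambda)\nabla\div u+\rho\nabla\Delta\rho .
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$ on $[0,\infty)\times\R^3$. The viscosities satisfy $\mu>0$ and $\nu\triangleq\lambda+2\mu>0$. We prescribe
\begin{equation}\label{data}
(\rho,u)|_{t=0}=(\rho_0,u_0),\qquad (\rho,u)\to(\rho^*,0)\quad\hbox{as }|x|\to\infty .
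\end{equation}

The density ranges over $I=(0,\rho_m)$, where $\rho_m\le\infty$. Up to an additive constant, $P=\rho W'-W$ for a free energy $W\in C^\infty(I)$. We write $c=\sqrt{P'}$ for the sound speed and make two assumptions.
\begin{itemize}
\item[(H1)] $W\ge0$ has exactly two zeros $\rho_g<\rho_l$, and $W''>0$ at both. Moreover, $W$ has a limit in $(0,\infty]$ at $0$, and $W(\rho)/\rho\to\infty$ as $\rho\to\rho_m$.
\item[(H2)] $(\rho c)'(\rho_g)>0$.
\end{itemize}
Thus $\rho_g$ and $\rho_l$ are the Maxwell densities of the vapor and of the liquid. Assumption (H2) says that the vapor pressure is a convex function of the specific volume, as it is for an ideal gas. The van der Waals law $P=T\rho/(1-b\rho)-a\rho^2$ satisfies (H1) at every subcritical temperature. For this law, (H2) reads $T>3a\rho_g(1-b\rho_g)^3$, which holds when the saturated vapor is dilute.

A vapor of density $\rho^*=\rho_g+\delta$, with $\delta>0$ small, is \emph{supersaturated}. Its sound speed is positive, so small perturbations decay. Classical nucleation theory predicts that this stability is only local: a droplet whose radius exceeds a critical value of order $1/\delta$ should grow without limit and condense all of the vapor. The purpose of this paper is to derive that prediction from \eqref{NSK} for spherically symmetric flows, and to identify the flow that emerges as $t\to\infty$.

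The physical energy gives no useful bound in this problem, since it tends to $-\infty$ like $-t^3$. We use instead the energy $H$ of the solution relative to an approximate droplet of radius $R(t)$. This quantity also grows. However, a spherical interface stays coherent as long as $H$ is small compared with its area. The argument therefore has two steps:
\begin{itemize}
\item construct an approximate droplet that is accurate for all $R\gtrsim 1/\delta$;
\item prove the bound
\begin{equation}\label{key}
H(t)\lesssim \delta^{1/3}R(t)^{5/3}\ll R(t)^2 .
\end{equation}
\end{itemize}

\subsection{Previous works}
The multi-dimensional theory of \eqref{NSK} is mostly a theory of one phase. Global solutions near a constant state were built by Hattori and Li \cite{HL}, and in critical spaces by Danchin and Desjardins \cite{DD}. Charve, Danchin and Xu \cite{CDX} proved their Gevrey analyticity. Motivated by the non-monotone van der Waals pressure, Song and Xu \cite{SX} treated states with zero sound speed and obtained the optimal decay of derivatives of every order; see also \cite{KN}. For special density-dependent coefficients, large weak solutions were constructed in \cite{BDL,AS}. Large strong solutions have been obtained recently in \cite{HMZ,HM}, and in \cite{CJ} for symmetric flows outside a ball.

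Less is known when two phases are present. Planar fronts were found by Slemrod \cite{Sl} and studied further in \cite{BG,CLSW}. Their one-dimensional stability was investigated in \cite{Z,BDDJ}. Giga, Kajiwara and Tsuda \cite{GKT} proved that non-degenerate, energetically stable two-phase equilibria in bounded domains are exponentially stable.

The critical nucleus was described by Cahn and Hilliard \cite{CH}. The motion of a droplet has been analyzed by formal expansions and by numerical computation, notably by Langer and Turski \cite{LT}, Skokov and Voskresensky \cite{SV} and Benilov \cite{Be}. Self-similar inviscid flows around an expanding sphere go back to Taylor \cite{Ta}, and they are a standard model for bubbles in first-order phase transitions \cite{KL}. For scalar bistable reaction-diffusion equations, the growth of large nuclei follows from the comparison principle \cite{AW}, which has no counterpart for \eqref{NSK}. We know of no earlier theorem that follows a curved, propagating phase boundary of \eqref{NSK} for all time.

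\subsection{Reformulation and main results}
Throughout, $\rho=\rho(t,r)$ and the velocity is $u(t,r)x/r$, where $r=|x|$. Then $\div u=u_r+2u/r$, and where $\rho>0$ the system becomes
\begin{equation}\label{rad}
\rho_t+\div(\rho u)=0,\qquad u_t+uu_r+\big(W'(\rho)-\Delta\rho\big)_r=\frac{\nu}{\rho}(\div u)_r .
\end{equation}
For a function $f$ we put $f(\rho|\br)\triangleq f(\rho)-f(\br)-f'(\br)(\rho-\br)$. We extend $W$ by its limit at $0$, and by $+\infty$ on $[\rho_m,\infty)$. The energy is
$$E(\rho,u)\triangleq\int_{\R^3}\Big(\frac12\rho u^2+W(\rho|\rho^*)+\frac12\rho_r^2\Big)dx .$$
Large waves may focus at the origin, so we work with a wide class of solutions.

\begin{defn}\label{def}
A spherically symmetric pair $(\rho,u)$ with $\rho\ge0$ is a finite energy solution of \eqref{NSK}-\eqref{data} if the following conditions hold.
\begin{itemize}
\item[(a)] $\rho-\rho^*$ is weakly continuous from $[0,\infty)$ to $H^1(\R^3)$, $u\in L^2_{loc}([0,\infty);\dot H^1(\R^3))$, $\rho(0)=\rho_0$, and the mass equation holds in the sense of distributions.
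\item[(b)] On the relatively open set $\Omega\triangleq\{(t,r):t\ge0,\ r>0,\ \rho(t,r)\in I\}$, one has $\rho_{rr}\in L^2_{loc}$, and the momentum equation holds weakly with initial velocity $u_0$.
\item[(c)] $E(\rho,u)(t)+\nu\int_0^t\|\div u\|_{L^2}^2\,dt'\le E(\rho_0,u_0)$ for almost every $t$.
\end{itemize}
\end{defn}

\begin{thm}\label{exist}
Assume (H1) and let $\delta=\rho^*-\rho_g$ be small. Let $(\rho_0-\rho^*,u_0)\in H^1\times L^2$ be spherically symmetric, with $\rho_0$ valued in a compact subset of $I$. Then a global finite energy solution exists.

Suppose in addition that $\int\sqrt W\,d\rho$ diverges at both ends of $I$ and that $|P|\le C(1+W)$. Then $\Omega=\{r>0\}$, and \eqref{NSK} holds in the sense of distributions on all of $(0,\infty)\times\R^3$.
\end{thm}

Let $Q_0$ be the planar equilibrium interface, defined by $Q_0'=-\sqrt{2W(Q_0)}$ and $Q_0(0)=\frac12(\rho_g+\rho_l)$. Its surface tension and its resistance to mass transfer are
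$$\sigma\triangleq\int_\R (Q_0')^2dz,\qquad K\triangleq\nu\rho_l^2\int_\R\frac{(Q_0')^2}{Q_0^4}\,dz .$$
In Section 2 we associate with each small $\delta>0$ a speed $s$ and a radius $R_c$, which satisfy
\begin{equation}\label{kelvin}
s=\frac{(\rho_l-\rho_g)W''(\rho_g)}{K}\,\delta+O(\delta^2),\qquad
R_c\triangleq\frac{2\sigma}{Ks}=\frac{2\sigma}{(\rho_l-\rho_g)W''(\rho_g)\,\delta}+O(1).
\end{equation}
The last expression is Kelvin's formula. We also construct a self-similar weak solution $(\rho_E,u_E)(r/t)$ of the compressible Euler equations. It consists of liquid at rest for $r<st$, a rarefaction wave that carries vapor inward for $st<r<c(\rho^*)t$, and the state $(\rho^*,0)$ beyond. Its jump at $r=st$ is a subsonic phase boundary with a viscous-capillary profile $Q=Q_0+O(\delta)$.

Our main result is the following.

\begin{thm}\label{main}
Assume (H1)-(H2), and fix a compact set $\mathcal K\subset I$. There exist $\alpha_0,C_0>0$ such that, for each $\alpha\in(0,\alpha_0)$, the following holds with some $C>0$ for all sufficiently small $\delta>0$. Suppose that the data are spherically symmetric, that $\rho_0$ is valued in $\mathcal K$, and that
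\begin{equation}\label{init}
\|\rho_0-\delta-Q_0(|x|-R_0)\|_{H^1}^2+\|u_0\|_{L^2}^2\le\delta^{-5/4},\qquad
\alpha\le\frac{R_0}{R_c}\le\frac1\alpha,\qquad\Big|\frac{R_0}{R_c}-1\Big|\ge\alpha .
\end{equation}
Let $\cR$ solve
\begin{equation}\label{law}
\dot\cR=s\Big(1-\frac{R_c}{\cR}\Big),\qquad\cR(0)=R_0 .
\end{equation}
Put $T_*=\infty$ if $R_0>R_c$, and otherwise define $T_*$ by $\cR(T_*)=\alpha R_c$. Then every finite energy solution has an interface position $Z(t)$ such that, for $t<T_*$,
\begin{equation}\label{track}
|Z(t)-\cR(t)|\le C\Big(\frac{\cR(t)}{\delta}\Big)^{1/3},\qquad
\sup_{r\ge Z(t)/2}|\rho(t,r)-Q_0(r-Z(t))|\le C\delta^{1/3}.
\end{equation}
Moreover, the following alternative holds.

\smallskip\noindent
{\rm(i) Growth.} If $R_0>R_c$, there is a constant $C_\delta$ such that, for all large $t$,
\begin{gather}
|Z(t)-st|\le C_\delta t^{1/3},\qquad \frac1{t^3}\int_{\R^3}\rho\,|u-u_E(r/t)|^2dx\le C_\delta t^{-2/3},\label{g1}\\
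|\rho(t,r)-Q(r-Z(t))|\le C_\delta t^{-1/6}\quad\hbox{if }|r-st|\le t^{1/2},\label{g2}\\
|\rho(t,r)-\rho_E(r/t)|\le C_\delta\frac{t^{5/6}}{r}\quad\hbox{if }|r-st|\ge t^{1/2}\hbox{ and }r\ge C_\delta t^{5/6}.\label{g3}
\end{gather}
{\rm(ii) Evaporation.} If $R_0<R_c$, then for all $t\ge T_*$,
\begin{equation}\label{evap}
\big|\{x:\rho(t,x)\ge\tfrac12(\rho_g+\rho_l)\}\big|\le C_0\,\alpha^3R_c^3 .
\end{equation}
\end{thm}

\begin{rem}
By \eqref{track}, the law \eqref{law} holds with a relative error $O(\delta^{1/3})$, uniformly on $[0,T_*)$. Since $\alpha$ is arbitrary, the threshold $R_c$ is sharp as $\delta\to0$. The jump in density across the interface is of order one, and the perturbation allowed in \eqref{init} is large. No relation between viscosity and capillarity is imposed.
\end{rem}

\begin{rem}
The limit flow in (i) is determined by $\rho^*$ and does not depend on the data. As $n\to\infty$, the functions $(\rho,u)(nt,nx)$ solve the Korteweg system with viscosity $\nu/n$ and capillarity $1/n^2$. Their data tend to the constant state, and yet they converge to the non-constant Euler flow $(\rho_E,u_E)$.
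\end{rem}

\begin{rem}
We do not treat non-symmetric perturbations. Nor do we prove uniqueness, or smoothness near the center of the droplet. Theorem \ref{main} holds whatever happens there: it applies to a classical solution during its lifespan, and to each of its finite energy continuations.
\end{rem}

Let us describe the proof of \eqref{key}. We use the relative energy for Korteweg fluids of Giesselmann, Lattanzio and Tzavaras \cite{GLT}, together with time-dependent shifts as in the theory of viscous shocks \cite{KV}. Two radii are modulated. The position $Z$ of the interface oscillates with the sound waves that cross it. A second radius $R$ is defined by the enclosed mass and changes only through condensation. We attach the vapor flow to $R$. The largest term produced by this flow then has a favorable sign.

The moving front produces quadratic terms of size $s$, which on their own would allow exponential growth. We absorb them by a local energy decay estimate, derived from three multipliers. The first is built from the linearization about $Q_0$. The other two are adapted from Kanel' \cite{Ka} and Morawetz \cite{Mo}.

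Section 2 constructs the approximate droplet. Section 3 contains the estimate of the relative energy. Theorem \ref{main} is proved in Section 4, and Theorem \ref{exist} in Section 5.

\section{Preliminary}
Constants $C,c_0>0$ may depend on $W,\nu,\alpha$ and $\mathcal K$, but not on $s$ or $t$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ for a two-sided bound. The symbol $o(1)$ denotes a quantity that tends to zero with $s$, uniformly in all other variables. We fix three smooth functions:
\begin{itemize}
\item $\phi\ge0$, supported in $(-1,1)$, with $\int\phi=1$;
\item $\chi$ nondecreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$;
\item $\eta(y)\triangleq\chi(4y)$.
\end{itemize}
We often use the elementary radial inequality
\begin{equation}\label{strauss}
r^2f(r)^2\lesssim\|f\|_{L^2(|x|>r)}\|f_r\|_{L^2(|x|>r)} .
\end{equation}

The first lemma is classical (see \cite{Sl,BG,CLSW}). We include the argument because we need the expansion.

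\begin{lem}\label{front}
For small $s>0$ there is a profile $Q$ with limits $\rho_\pm$ at $\pm\infty$ such that, with $U\triangleq s(1-\rho_-/Q)$,
\begin{equation}\label{tw}
Q(U-s)=-s\rho_-,\qquad (U-s)U'+(W'(Q)-Q'')'=\nu U''/Q .
\end{equation}
The limits satisfy
$$\rho_--\rho_l\asymp s,\qquad\rho_+-\rho_g=\frac{Ks}{(\rho_l-\rho_g)W''(\rho_g)}+O(s^2).$$
For some $\gamma_0>0$, the function $Q-\rho_\pm-(Q_0-Q_0(\pm\infty))$ and its derivatives are $O(se^{-2\gamma_0|z|})$ on $\pm z\ge0$.
\end{lem}

\begin{proof}
With $j=s\rho_-$, one integration turns \eqref{tw} into
$$QQ''-\tfrac12(Q')^2=P(Q)+j^2/Q-\Pi-\nu jQ'/Q^2,$$
where $\Pi$ is a constant. For small $(j,\Pi)$, this planar system has two saddles $\rho_\pm$, given by $P(\rho_\pm)+j^2/\rho_\pm=\Pi$. The unstable orbit of $\rho_-$ and the stable orbit of $\rho_+$ reach the line $Q=Q_0(0)$. By the stable manifold theorem, they depend smoothly on $(j,\Pi)$ in exponentially weighted norms. Along any orbit,
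$$\Big(\frac{\frac12(Q')^2-W(Q)-\Pi}{Q}+\frac{j^2}{2Q^2}\Big)'=-\nu j\frac{(Q')^2}{Q^4}.$$
Hence the two half orbits meet exactly when a smooth equation of the form
$$\Pi\big(\rho_g^{-1}-\rho_l^{-1}\big)=jK\rho_l^{-2}+O(j^2+\Pi^2)$$
holds. The implicit function theorem gives $\Pi=sK\rho_g/(\rho_l-\rho_g)+O(s^2)$. The expansions follow from $P'=\rho W''$.
\end{proof}

We put $u_+\triangleq U(+\infty)$, so that $-u_+\asymp s$. The operator $L_0\triangleq-\partial_z^2+W''(Q_0)$ annihilates $Q_0'$, which does not change sign. Thus $0$ is its lowest eigenvalue, and it is simple and isolated. Since $\int Q_0'\phi\ne0$, it follows that
\begin{equation}\label{gap}
\langle L_0f,f\rangle\ge c_0\|f\|_{H^1(\R)}^2-C\Big(\int f\phi\Big)^2 .
\end{equation}
The value of $R_c$ is dictated by the solvability condition in the next lemma.

\begin{lem}\label{corr}
Let $U_0\triangleq1-\rho_l/Q_0$. There is a function $Q_1$ with $\int Q_1\phi=0$ such that
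\begin{equation}\label{Q1}
L_0Q_1=2Q_0'+\frac{2\sigma\nu}{K}\int_z^\infty\frac{U_0''}{Q_0}\,dz' .
\end{equation}
It converges exponentially, with its derivatives, to $0$ at $+\infty$ and to a constant $q_->0$ at $-\infty$.
\end{lem}

\begin{proof}
Note that $\nu\int(U_0')^2=K$. Integration by parts gives
$$\nu\int_\R\frac{U_0''}{Q_0}=\frac K{\rho_l},\qquad
\nu\int_\R Q_0'(z)\int_z^\infty\frac{U_0''}{Q_0}\,dz'\,dz=\nu\int_\R U_0U_0''=-K .$$
So the right side of \eqref{Q1} is orthogonal to $Q_0'$ and tends to $2\sigma/\rho_l$ at $-\infty$. Set $q_-=2\sigma/(\rho_lW''(\rho_l))$. The equation for $Q_1-q_-(1-\chi)$ has an exponentially decaying right side that is orthogonal to $Q_0'$. It therefore has an exponentially decaying solution. Adding a multiple of $Q_0'$ gives the normalization.
\end{proof}

We decrease $\gamma_0$ so that $Q_0$ and $Q_1$ also converge at the rate $e^{-2\gamma_0|z|}$. Next we construct the flow of the vapor.

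\begin{lem}\label{euler}
For small $s$, the radial Euler equations have a smooth solution $(\rho_e,u_e)(\xi)$, $\xi=r/t$, on an interval $[s/2,c^*)$. It equals $(\rho_+,u_+)$ at $\xi=s$ and tends to $(\rho^*,0)$ as $\xi\to c^*$. Here $c^*=c(\rho^*)$, and $\rho^*=\rho_+ +O(s^2)$ depends continuously on $s$. Moreover, $u_e<0<u_e'$ and, for $j\ge0$,
\begin{equation}\label{eb}
|u_e|\lesssim\frac{s^3}{\xi^2},\qquad|\rho_e-\rho^*|+\Big|u_e'+\frac{2u_e}{\xi}\Big|\lesssim\frac{s^3}{\xi},\qquad
|u_e^{(j+1)}|+\frac{|\rho_e^{(j+1)}|}{\xi}\lesssim\frac{s^3}{\xi^3\min(\xi,c^*-\xi)^j}.
\end{equation}
\end{lem}

\begin{proof}
Put $y=-u_e$, $S=c(\rho_e)-\xi-y$ and $A=\xi(c+\xi+y)/(2c^2)$. The equations are
\begin{equation}\label{ode}
y'=-\frac{y}{AS},\qquad\rho_e'=-\frac{\rho_e(\xi+y)}{c^2}\,y' .
\end{equation}
On $[s/2,s]$ we have $AS\asymp\xi$, and the solution exists with $y\asymp s$. Let $[s,c^*)$ be the maximal interval on which $S>0$ and $\rho_e$ stays near $\rho_g$. There $y>0$, $A\le1$ and $AS\le\xi/2$. Hence $\xi^2y$ decreases, and $y\lesssim s^3/\xi^2$. Integrating the second equation by parts shows that $\rho_e$ increases by at most $Cs^3/\xi$ on $[\xi,c^*)$. Thus $\rho_e$ has a limit $\rho^*=\rho_++O(s^2)$, the endpoint $c^*$ is finite, and $S\to0$ there.

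We have $S'=-1+\Gamma|y'|$, where $\Gamma=1+\rho_ec'(\xi+y)/c^2$ lies between $1$ and $(\rho c)'/c$. By (H2), $\Gamma>0$. Therefore
$$\Big(\frac yS\Big)'=\frac y{S^2}\Big(1-\frac1A-\Gamma|y'|\Big)\le0 .$$
For $\xi\le c(\rho_g)/2$ we have $S\asymp1$. For larger $\xi$, the monotonicity gives $y\lesssim s^3S$. Consequently $y\to0$ at $c^*$, so that $c^*=c(\rho^*)$. In this range we also get $|y'|\lesssim s^3$, and thus $S\asymp c^*-\xi$.

Altogether $AS\asymp\ell\triangleq\min(\xi,c^*-\xi)$ and $y/\ell\lesssim s^3/\xi^3$. Differentiating \eqref{ode} gives by induction $|(AS)^{(j)}|\lesssim\ell^{1-j}$, $|y^{(j)}|\lesssim y\ell^{-j}$ and $|\rho_e^{(j)}|\lesssim\xi y\ell^{-j}$ for $j\ge1$. Together with $u_e'+2u_e/\xi=(\xi+y)\rho_e'/\rho_e$, this proves \eqref{eb}. Finally, $|\rho^*-\rho_e(\xi)|\lesssim y(\xi)$. So the continuity of $\rho^*$ follows from continuous dependence on compact subintervals.
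\end{proof}

By Lemmas \ref{front} and \ref{euler} and the intermediate value theorem, every $\rho^*=\rho_g+\delta$ with small $\delta>0$ is attained for some $s$, which obeys \eqref{kelvin}. We fix such an $s$. Extend $(\rho_e,u_e)$ by $(\rho^*,0)$ for $\xi\ge c^*$. The flow $(\rho_E,u_E)$ is defined as $(\rho_-,0)$ for $\xi<s$ and as $(\rho_e,u_e)$ for $\xi>s$.

We now glue these pieces together. Let $R\ge\alpha R_c/2$ and $|Z-R|\le R/4$, and set
$$z=r-Z,\quad\tau=\frac Rs,\quad\theta=1-\frac{R_c}R,\quad b=\theta s,\quad\ep=\frac sR,\quad Y=1+|Z-R| .$$
Note that
\begin{equation}\label{scales}
|\theta|\lesssim1,\qquad R^{-1}\lesssim s,\qquad R^{-2}\lesssim\ep\lesssim s^2 .
\end{equation}
From now on, $\chi$, $\phi$ and the profiles are evaluated at $z$, and $\eta$ at $r/R$, unless another argument is shown. We smooth the Euler flow at the sound cone by setting
$$(\rho^o,u^o)\triangleq(\rho^*,0)+\chi(c^*\tau-r)\,(\rho_e-\rho^*,u_e)(r/\tau).$$
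The approximate droplet is
\begin{equation}\label{ref}
\begin{aligned}
\br&\triangleq\rho_-+\frac{q_-}R+\eta\Big(Q-\rho_-+\frac{Q_1-q_-}{R}\Big)+\chi(\rho^o-\rho_+),\\
\bu&\triangleq\theta\big(\eta U+\chi(u^o-u_+)\big).
\end{aligned}
\end{equation}
For $r\le R/4$ it is a uniform liquid at rest. If both $Z$ and $R$ move with speed $b$, its residuals in \eqref{rad} are
\begin{equation}\label{res}
\begin{aligned}
e_1&\triangleq b(\partial_Z+\partial_R)\br+\div(\br\bu),\\
e_2&\triangleq b(\partial_Z+\partial_R)\bu+\bu\bu_r+(W'(\br)-\Delta\br)_r-\nu\br^{-1}(\div\bu)_r .
\end{aligned}
\end{equation}
Put $L\triangleq W''(\br)-\Delta$, $p\triangleq-\partial_Z\br$ and $g\triangleq-\partial_Z\bu$. We write $\cO(\kappa)$ for a function that vanishes for $r\le R/4$ and is bounded, with two $r$-derivatives, by $C\kappa e^{-\gamma_0|z|}$.

\begin{lem}\label{approx}
We have $\br=Q_0+O(s)$, $\bu=O(s)$, $0\le\chi u^o_r\lesssim\ep$, and
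\begin{gather}
p=\eta Q_0'+\cO(s),\qquad Lp=\cO(s),\qquad g=\cO(s),\qquad\br_r=p+O(\ep),\label{a1}\\
\bu_r=g+\theta\chi u_r^o+O(s\ep),\qquad\partial_r^j\div\bu=\cO(s)+O(s\ep)\quad(j=0,1),\label{a2}\\
|\partial_R\bu|+|\partial_R\br|+|L\partial_R\br|\lesssim sR\,r^{-2}\quad\hbox{for }r\ge R/4 .\label{a3}
\end{gather}
The residuals have the form
\begin{equation}\label{a4}
e_1=-\frac{bq_-}{R^2}(1-\chi)+\cO(\ep Y)+e_1^o,\qquad
e_2=-\frac{\nu}{\br}G_r+\cO\Big(s\ep Y+\frac Y{R^2}\Big)+e_2^o,
\end{equation}
where $G=\cO(\ep Y)$. Here $e_1^o$ is supported in $1\le c^*\tau-r\le2$, $e_2^o$ is supported in $r\ge R/4$, and
\begin{equation}\label{a5}
\|e_i^o\|_{L^2(dr)}\lesssim\ep,\qquad\int r(|e_1^o|+|Le_1^o|)\,dr\lesssim s^3,\qquad\int r|e_2^o|\,dr\lesssim s\log R .
\end{equation}
\end{lem}

\begin{proof}
The cutoff $\eta$ acts only where $|z|\ge R/4$, so the errors it causes are exponentially small in $R$. Let $\ell=\min(r,c^*\tau-r)$. For $R/2\le r\le c^*\tau-1$, the bounds \eqref{eb} give
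\begin{equation}\label{ob}
\begin{gathered}
|\partial_r^{j+1}u^o|\lesssim\frac{sR^2}{r^3\ell^j},\qquad|\partial_r^{j+1}\rho^o|\lesssim\frac{s^2R}{r^2\ell^j},\qquad|\div u^o|\lesssim\frac{s^3}r,\\
\frac{|u^o|}{R}+|\partial_R\partial_r^ju^o|\lesssim\frac{sR}{r^2},\qquad|\partial_R\partial_r^j\rho^o|\lesssim\frac{s^2}r .
\end{gathered}
\end{equation}
Also $u_r^o\ge0$, because $u_e<0<u_e'$. Since $L_0Q_0'=0$, differentiating \eqref{ref} now yields \eqref{a1}-\eqref{a3}.

Let $e_i^{in}$, $e_i^{out}$ and $e_i^+$ denote the expressions \eqref{res} evaluated at $(Q+Q_1/R,\theta U)$, $(\rho^o,\theta u^o)$ and $(\rho_+,\theta u_+)$, respectively. By \eqref{tw}, up to errors $O(\ep e^{-\gamma_0|z|})$,
\begin{align*}
e_1^{in}-\chi e_1^+&=-bq_-R^{-2}(1-\chi),\\
e_2^{in}-\chi e_2^+&=(1-\theta)s\,\frac{\nu U_0''}{Q_0}+\frac1R(L_0Q_1)'-\frac2rQ_0''=\Big(\frac2R-\frac2r\Big)Q_0'' .
\end{align*}
The last equality uses \eqref{Q1} and $(1-\theta)s=2\sigma/(KR)$. Its right side is $O(YR^{-2}e^{-\gamma_0|z|})$.

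Next, $b\partial_R=\theta\partial_\tau$. As a function of $(\tau,r)$, the pair $(\rho^o,u^o)$ solves the Euler equations up to errors $\mathsf e_1,\mathsf e_2$. These are supported in $1\le c^*\tau-r\le2$ and are $O(s^3/\tau)$ together with their derivatives. We find $e_1^{out}=\theta\mathsf e_1$ and
$$e_2^{out}=\theta^2\mathsf e_2+\frac{bR_c}{R^2}u^o+(1-\theta^2)W'(\rho^o)_r-(\Delta\rho^o)_r-\frac{\nu\theta}{\rho^o}(\div u^o)_r
=O\Big(\frac s{r^2}+\frac{sR^2}{r^3\ell}\Big).$$
Both vanish for $r\ge c^*\tau-1$. Hence $\chi e_i^{out}$ satisfies \eqref{a5}.

It remains to consider $e_i-e_i^{in}-\chi(e_i^{out}-e_i^+)$ for $z\ge1$. By the mean value theorem, each of its terms contains a factor that decays exponentially in $z$. Each also contains one of the factors
$$u^o-u_+=O(\ep(Y+z)),\qquad\rho^o-\rho_+=O(s\ep(Y+z)),$$
or a derivative of these, which is $O(\ep)$. So this difference is $\cO(\ep Y)$. For $i=2$, the undifferentiated factor $u^o-u_+$ always has a coefficient $O(s)$, except in the term $-\nu\br^{-1}\theta\chi''(u^o-u_+)$. We take $G=\theta\chi'(u^o-u_+)$ and include the remaining terms of type $\cO(\ep)$ in $e_2^o$.
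\end{proof}

\section{Uniform bounds on the growth of the relative energy}
Let $(\rho,u)$ be a finite energy solution, and put $\Theta(z)=\int_z^\infty\phi$. The two radii $Z(t)$ and $R(t)$ are defined by
\begin{equation}\label{mod}
\int\rho(t,r)\phi(r-Z)\,dr=\int Q\phi\,dz,\qquad\frac{\rho_-R^3}{3}=\int\rho(t,r)\Theta(r-Z)\,r^2dr .
\end{equation}
We insert them in \eqref{ref} and set
$$w\triangleq\rho-\br,\qquad v\triangleq u-\bu,\qquad\cE\triangleq\int_{\R^3}\Big(\frac12\rho v^2+W(\rho|\br)+\frac12w_r^2\Big)dx .$$
The first condition in \eqref{mod} means that $\int w\phi\,dr=0$. Since only an energy inequality is available, we work with
\begin{equation}\label{H}
H(t)\triangleq E(\rho_0,u_0)-\nu\int_0^t\|\div u\|_{L^2}^2dt'+(\cE-E)(t).
\end{equation}
By Definition \ref{def}(c), $\cE\le H$ almost everywhere.

In this section we assume that, on an interval $[0,T]$, the radii are continuous and
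\begin{equation}\label{boot}
R\ge\frac{\alpha R_c}2,\qquad|Z-R|\le\frac R4,\qquad\sup_{r\ge R/16}|w|\le s^{1/4},\qquad H\le s^{1/3}R^{5/3}.
\end{equation}
Then $\int\rho\phi'dr=-\int Q_0'\phi+o(1)$ is bounded away from zero. By the implicit function theorem and the mass equation, $Z$ and $R$ are absolutely continuous. The difference $\cE-E$ is an affine functional of $(\rho,\rho u)$ with smooth, exponentially decaying coefficients. It involves $\rho u$ only on the set $r\ge R/4$, which lies in $\Omega$. Hence $H$ is absolutely continuous too, and $H(0)=\cE(0)$.

\begin{lem}\label{coer}
Under \eqref{boot}, for almost every $t$,
\begin{gather}
\int_{\R^3}(\rho v^2+w_r^2)\,dx+\int_{r\ge R/16}w^2dx\lesssim H,\qquad|w|\lesssim\frac{\sqrt H}r\quad\hbox{for }r\ge C\sqrt H,\label{c1}\\
\|w\|_{L^1(|x|<2R)}\lesssim R^{3/2}\sqrt H,\qquad Y^2\lesssim1+H/R .\label{c2}
\end{gather}
\end{lem}

\begin{proof}
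For $r\ge R/16$ we have $W(\rho|\br)=\frac12(W''(Q_0)+o(1))w^2$. Fix a large $z_0$, so that $W''(Q_0)\ge c_0$ for $|z|\ge z_0/2$. Take a partition of unity $\phi_1^2+\phi_2^2=1$ with derivatives $O(1/z_0)$, where $\phi_1$ is supported in $|z|<z_0$ and equals $1$ on $|z|\le z_0/2$. Applying \eqref{gap} to $\phi_1w$ gives
$$\int_{|z|<z_0}\big(w_r^2+W''(Q_0)w^2\big)dr\gtrsim\int_{|z|<z_0}(w_r^2+w^2)\,dr .$$
On this interval $r^2=(1+o(1))Z^2$. So the part of $\cE$ over $r\ge R/16$ controls the integral of $\rho v^2+w^2+w_r^2$ there.

For $r\le R/16$, the reference density is a constant with $\br-\rho_l\asymp s$. Thus $W'(\br)\asymp s$ and $W(\br)=O(s^2)$. Let $J$ be a small fixed neighborhood of $\rho_g$. By (H1),
$$W(\rho|\br)\gtrsim\min(w^2,|w|)\quad\hbox{if }\rho\notin J,\qquad W(\rho|\br)\gtrsim s\quad\hbox{if }\rho\in J .$$
This proves the first bound in \eqref{c1}.

Let $r_0$ be the largest radius at which $|w|$ equals a small fixed constant, with $r_0=0$ if there is none. Then $\int_{r>r_0}w^2dx\lesssim H$. By \eqref{strauss}, $|w|\lesssim\sqrt H/r$ for $r\ge r_0$, and in particular $r_0\lesssim\sqrt H$. This completes the proof of \eqref{c1}.

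The set $\{r\le R/16,\ \rho\in J\}$ lies in the ball of radius $r_0$. Its volume is therefore at most
$$C\min(H/s,H^{3/2})\le Cs^{-1/2}H^{5/4}\lesssim R^{3/2}\sqrt H,$$
where we used \eqref{boot} and \eqref{scales}. The $L^1$ bound follows. Finally, \eqref{mod} gives
$$|R^3-Z^3|\lesssim R^2+\|w\|_{L^1(|x|<2R)},$$
which is the bound on $Y$.
\end{proof}

In the rest of this section, $\|\cdot\|$ is the norm of $L^2((R/8,\infty);dr)$, and suprema are taken over the same half line. Let $\omega=1/\cosh(\gamma z)$, where $\gamma\le\gamma_0/4$ is a small constant to be chosen in Step 2 below. We define
\begin{gather*}
h\triangleq\frac H{R^2},\qquad d\triangleq\frac1{R^2}\int_{\R^3}(\div v)^2dx,\qquad v_0\triangleq\int v\phi\,dr,\\
a\triangleq\|\omega w\|^2+\|\omega w_r\|^2,\qquad k\triangleq\|\chi w_r\|^2+\|\chi w_{rr}\|^2,\qquad m\triangleq\sqrt d+s\sqrt a+\ep Y .
\end{gather*}
Thus $h$ and $d$ are the energy and the dissipation per unit area. The quantities $a$ and $v_0^2$ measure the perturbation at the interface, and $k$ measures its gradient in the vapor. Lemma \ref{coer}, \eqref{boot} and \eqref{scales} give
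\begin{equation}\label{small}
h\le\ep^{1/3},\qquad\|(w,w_r,v)\|+\sup|w|\lesssim\sqrt h\lesssim s^{1/3},\qquad m^2\lesssim d+s^2a+s\ep^{4/3}.
\end{equation}
In particular $(\ep Y)^2\lesssim s\ep^{4/3}$. Since $\int(\div v)^2dx=\int(v_r^2+2v^2/r^2)dx$, we also have
\begin{equation}\label{vel}
\|v_r\|+\|v/r\|\lesssim\sqrt d,\qquad|v-v_0|\lesssim(1+|z|)^{1/2}\sqrt d,\qquad\sup r|v|\lesssim R(hd)^{1/4}.
\end{equation}

\begin{lem}\label{modul}
Let $\beta_1\triangleq\dot Z-b$ and $\beta_2\triangleq\dot R-b$. Under \eqref{boot},
\begin{equation}\label{beta}
|\beta_1-v_0|+|\beta_2|\lesssim m,\qquad|\dot Z|+|\dot R|\lesssim s^{1/3}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{tw}, the mass flux on the support of $\phi$ is
$$j_*\triangleq\rho(u-\dot Z)=-b\rho_-+\theta(U-s)(w+Q_1/R)+\rho(v-\beta_1).$$
Differentiating \eqref{mod} gives
$$\int j_*\phi'\,dr=\int\frac{2\rho u}r\phi\,dr,\qquad\rho_-R^2\dot R=-\int j_*\phi\,r^2dr .$$
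The first identity and \eqref{vel} yield $|\beta_1-v_0|\lesssim m$. The second then yields $|\beta_2|\lesssim m$, since $r^2/R^2=1+O(Y/R)$ on the support of $\phi$. The same identities also give $|\beta_1|+|\beta_2|\lesssim s+\|v\|$.
\end{proof}

The following proposition is the core of the paper.

\begin{prop}\label{energy}
Assume \eqref{boot} with $s$ small. Then there is an absolutely continuous function $\cF=(1+o(1))H$ such that
\begin{equation}\label{mainineq}
\dot\cF+c_0R^2m^2\le\frac C{R^2}\,\cF+o(1)\,s^{4/3}R^{2/3}.
\end{equation}
\end{prop}

\begin{proof}
Put
$$f_1=e_1-\beta_1p+\beta_2\partial_R\br,\qquad f_2=e_2-\beta_1g+\beta_2\partial_R\bu,\qquad N=W'(\rho)-W'(\br).$$
The perturbation satisfies
\begin{gather}
w_t+(\rho v+w\bu)_r=F_1\triangleq-f_1-\frac2r(\rho v+w\bu),\label{eqw}\\
v_t+\Big(\bu v+\frac{v^2}2+N-\Delta w\Big)_r-\frac\nu\rho(\div v)_r=F_2\triangleq-f_2-\frac{\nu w}{\rho\br}(\div\bu)_r,\label{eqv}
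\end{gather}
where the second equation is used only for $r>R/16$.

\medskip
\underline{\textit{Step 1: Relative energy}}

We claim that
\begin{multline}\label{id}
\dot H+\nu R^2d=-\int(\rho v^2+w_r^2)\bu_r\,dx-\int\Big(P(\rho|\br)+\frac{w_r^2}2\Big)\div\bu\,dx\\
-\int w\Big(w_r+\frac{\nu v}{\br}\Big)(\div\bu)_r\,dx-\int(\rho vf_2+wLf_1)\,dx .
\end{multline}
For smooth solutions $H=\cE$, and \eqref{id} follows on multiplying \eqref{eqw} by $N-\Delta w$ and \eqref{eqv} by $\rho v$. In general, \eqref{id} is a formula for the derivative of the affine functional $\cE-E$. This derivative is given by the weak form of the equations, with the test functions $W'(\br)-W'(\rho^*)-\Delta\br-\frac12\bu^2$ and $\bu$. Its rearrangement into \eqref{id} is an identity at fixed time, as in \cite{GLT}. On $r\le R/4$ it involves only the integral of $\rho$. On $r\ge R/4$ it involves only first derivatives of $\rho$ and $u$, with $\rho$ in a compact subset of $I$. So it extends to our solutions by density.

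We divide \eqref{id} by $R^2$ and use Lemma \ref{approx}, Lemma \ref{coer} and \eqref{small}-\eqref{beta}. The terms on the right fall into seven groups.

\begin{enumerate}
\item The terms $-\rho v^2g$ and $\beta_1\rho vg$ combine into $-\rho v(v-\beta_1)g$. They contribute at most $Cs(|v_0|+m)m$.

\item The term $w_r^2g$, the term $\beta_1wLp$, and the parts $\cO(s)$ of $\div\bu$ and $(\div\bu)_r$ contribute at most $Cs\sqrt a\,(\sqrt a+|v_0|+m)$.

\item Since $0\le\chi u_r^o\lesssim\ep$ and $-\theta\le R_c/R$, we have the one-sided bound $-\theta\chi u_r^o\lesssim R^{-2}$. Hence the remaining parts of \eqref{a2} contribute at most $C(R^{-2}+s\ep)h$.

\item We write
$$\int\frac\rho\br\,vG_r\,dx=-\int G\div v\,dx+\int\frac w\br\,vG_r\,dx .$$
This term, the part $\cO(s\ep Y)$ of $e_2$ and the part $\cO(\ep Y)$ of $e_1$ contribute at most $C\ep Y(\sqrt d+\sqrt a+s|v_0|)$.

\item By \eqref{vel}, $e_2^o$ and the part $\cO(YR^{-2})$ of $e_2$ contribute at most
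$$C(\ep\log R+YR^{-2})(hd)^{1/4}.$$
On the support of $e_1^o$ we have $r\asymp R/s$ and $|w|\lesssim(hk)^{1/4}$. So $e_1^o$ contributes at most $Cs\ep(hk)^{1/4}$.

\item By \eqref{c2}, the first term of $e_1$ contributes at most $C\ep(h/R)^{1/2}\lesssim\ep^{17/12}$.

\item By \eqref{a3} and \eqref{c2}, the terms with $\beta_2$ contribute at most $Cm(s\ep h)^{1/2}$.
\end{enumerate}

We now apply Young's inequality. In the fifth group, it leaves a small multiple of $d$, the term $s^4k$, and a constant times
$$(\ep\log R+YR^{-2})^{4/3}h^{1/3}\lesssim o(1)\ep^{4/3}+R^{-2}h .$$
Here we used $\log R\lesssim|\log\ep|$ and $Y^2\lesssim1+Rh$. In the other groups we use
\begin{gather*}
s|v_0|(\sqrt a+m)\lesssim s^{5/4}v_0^2+s^{3/4}(a+m^2),\qquad m(s\ep h)^{1/2}\le s^{1/2}(m^2+\ep^{4/3}),\\
\ep Y(\sqrt a+\sqrt d)\lesssim s^{3/4}(a+d)+s^{1/4}\ep^{4/3}.
\end{gather*}
We conclude that
\begin{equation}\label{step1}
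\frac{\dot H}{R^2}+\frac\nu2d\le C\Big(s^{3/4}a+s^{5/4}(v_0^2+k)+\frac h{R^2}\Big)+o(1)\ep^{4/3}.
\end{equation}

\medskip
\underline{\textit{Step 2: Local energy decay}}

It remains to control $a$, $k$ and $v_0^2$. All integrals in this step are with respect to $dr$. Put $\cD=\partial_t+\dot Z\partial_r$, and rewrite \eqref{eqw}-\eqref{eqv} as
\begin{equation}\label{eq2}
w_t+uw_r=F_3,\qquad v_t+uv_r+(N-\Delta w)_r-\frac\nu\rho(\div v)_r=F_4,
\end{equation}
where $F_3=-\rho\div v-w\div\bu-v\br_r-f_1$ and $F_4=F_2-v\bu_r$. In $F_3$ and $F_4$, the functions $p$ and $g$ appear multiplied by $\beta_1-v$. Also $\sup|u|\lesssim s^{1/3}+\sqrt d$. Lemmas \ref{approx} and \ref{modul} therefore give
\begin{equation}\label{F}
\|F_3\|+\|F_4\|\lesssim m,\qquad\|\omega\cD w\|\lesssim m+s^{1/3}\sqrt a,\qquad\|\chi w_t\|\lesssim m+\sqrt k .
\end{equation}

The computations below are legitimate because, locally in $r$, both $v$ and $w_r$ lie in $L^2_tH^1$ and have time derivatives in $L^2_tH^{-1}$. At infinity one first replaces $\chi(z)$ by $\chi(z)(1-\chi(r-n))$. The additional terms are either absorbed or tend to zero in $L^1_t$ as $n\to\infty$. This also shows that $k\in L^1(0,T)$.

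\smallskip
\emph{The density at the interface.} Let $\tilde w=\eta(2r/R)w$, regarded as a function of $z\in\R$. Define
$$\zeta\triangleq\eta(2r/R)\Big(\int_{-\infty}^z\omega^2\tilde w-\frac{\rho_l-Q_0(z)}{\rho_l-\rho_g}\int_\R\omega^2\tilde w\Big),\qquad M_1\triangleq-\int v\zeta .$$
The bracket vanishes at both infinities, and its derivative is $\omega^2\tilde w$ plus a multiple of $Q_0'$. Hence $|\zeta|\lesssim\omega\sqrt a$ and $\|\zeta_r/\omega\|\lesssim\sqrt a$. Terms in which the cutoff is differentiated contribute $O(e^{-c_0R})=O(\ep^{4/3})$, and we omit them. With this convention $|\cD\zeta|\lesssim\omega\|\omega\cD w\|$. By \eqref{eq2},
\begin{multline*}
\dot M_1=-\int(\zeta_rN+\zeta_{rr}w_r)+\int\frac2r\zeta_rw_r+\nu\int\Big(\frac\zeta\rho\Big)_r\div v\\
+\int\zeta\big((u-\dot Z)v_r-F_4\big)-\int v\,\cD\zeta .
\end{multline*}
We have $N=(W''(Q_0)+o(1))w$ and $L_0Q_0'=0$. So the first integral equals, up to $o(1)a$,
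$$\langle L_0\tilde w,\omega^2\tilde w\rangle=\langle L_0(\omega\tilde w),\omega\tilde w\rangle-\int(\omega')^2\tilde w^2 .$$
Now $|\omega'|\le\gamma\omega$, and $\int\omega\tilde w\phi=\int(\omega-1)w\phi=O(\gamma^2)\|\omega\tilde w\|$. By \eqref{gap} we can fix $\gamma$ so that this quantity is at least $c_0a-C\ep^{4/3}$. The other four integrals are bounded by
$$Ca/R+C\sqrt a\,m+C(|v_0|+\sqrt d)(m+s^{1/3}\sqrt a).$$
Using $|v_0|m\le s^{3/5}v_0^2+s^{-3/5}m^2$ and \eqref{small}, we obtain
\begin{equation}\label{M1}
\dot M_1+c_0a\lesssim s^{-3/5}d+s^{3/5}v_0^2+\ep^{4/3}.
\end{equation}

\smallskip
\emph{The density gradient in the vapor.} Let $M_2\triangleq\int\chi^2vw_r$. Then
\begin{multline*}
\dot M_2=-\int\chi^2w_rN_r-\int(\chi^2w_r)_r\Delta w-\nu\int\Big(\frac{\chi^2w_r}\rho\Big)_r\div v\\
+\int\chi^2w_r(F_4-uv_r)-\int\chi^2v_rw_t-\int(\chi^2)'v\,\cD w .
\end{multline*}
Here $N_r=W''(\rho)w_r+(W''(\rho)-W''(\br))\br_r$, and $W''(\rho)\ge c_0$ for $z\ge z_0$. So the first two terms are at most $-c_0k+C(a+\ep^2)$. Since $\sup|\chi w_r|\lesssim\sqrt{a+k}$, the next three are $O(\sqrt{a+k}\,m+m^2)$, by \eqref{small} and \eqref{F}. The last one is bounded by $C(|v_0|+\sqrt d)(m+s^{1/3}\sqrt a)$. Thus
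\begin{equation}\label{M2}
\dot M_2+c_0k\lesssim a+s^{-3/5}d+s^{3/5}v_0^2+\ep^{4/3}.
\end{equation}

\smallskip
\emph{The velocity at the interface.} Let $M_3\triangleq-\int\chi^2wv$. Equations \eqref{eqw}-\eqref{eqv} imply the exact identity
\begin{multline*}
(wv)_t+\Big(\frac12\br v^2+\bu vw+wv^2+wN-W(\rho|\br)\Big)_r\\
=-\br_r\Big(\frac{v^2}2+W'(\rho|\br)\Big)-\bu_rvw+w\Big((\Delta w)_r+\frac\nu\rho(\div v)_r\Big)+vF_1+wF_2 .
\end{multline*}
We multiply it by $\chi^2$ and integrate. The main terms in $-\dot M_3$ are
$$\frac12\int(\chi^2)'\br v^2+\int\chi^2p\Big(\beta_1v-\frac{v^2}2\Big)
=\frac{v_0^2}2\Big(\int(\chi^2Q_0)'dz+o(1)\Big)+O\big((|v_0|+m)m\big),$$
and $\int(\chi^2Q_0)'dz=\rho_g>0$. The other terms are estimated as follows.
\begin{itemize}
\item The cubic term $\int(\chi^2)'wv^2$ is $o(1)(v_0^2+d)$.
\item The capillary and viscous terms are $O(a+k+m^2)$ after one integration by parts.
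\item The remaining terms with an exponentially localized coefficient contain a factor $w$ or $\ep Y$. They are bounded by $C(|v_0|+\sqrt a+m)(\sqrt a+m)$.
\item The parts $O(\ep)$ of $\br_r$ and $\bu_r$, the part $O(s\ep)$ of $(\div\bu)_r$, and the last term of $F_1$ give $O(h/R)$. The terms with $\beta_2$ give $O(m\sqrt{h/R})$.
\item By \eqref{a5}, the terms $e_i^o$ give $O\big(\ep\log R\;h^{1/4}(a+k+d)^{1/4}\big)$.
\end{itemize}
Since $h/R\le s^{-1}\ep^{4/3}$, we arrive at
\begin{equation}\label{M3}
\dot M_3+c_0v_0^2\lesssim a+k+d+s^{-1}\ep^{4/3}.
\end{equation}

\medskip
\underline{\textit{Step 3: Combination}}

Set $M=s^{2/3}M_1+sM_2+s^{7/6}M_3$. Then $|M|\lesssim s^{2/3}h$. Since $\frac23+\frac35>\frac76$, the estimates \eqref{M1}-\eqref{M3} give, for small $s$,
\begin{equation}\label{M}
\dot M+c_0\big(s^{2/3}a+sk+s^{7/6}v_0^2\big)\lesssim s^{1/15}d+s^{1/6}\ep^{4/3}.
\end{equation}
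The left side absorbs the terms $s^{3/4}a$ and $s^{5/4}(v_0^2+k)$ in \eqref{step1}. Define $\cF=H+R^2M$. The derivative of the factor $R^2$ is harmless, because
$$R^{-1}|\dot RM|\lesssim s^{2/3}(s+m)h/R\lesssim s^{2/3}(m^2+\ep^{4/3}).$$
Adding \eqref{step1} and \eqref{M}, we get
$$R^{-2}\dot\cF+c_0(d+s^{2/3}a)\le CR^{-2}h+o(1)\ep^{4/3}.$$
In view of \eqref{small} and $R^2\ep^{4/3}=s^{4/3}R^{2/3}$, this proves \eqref{mainineq}.
\end{proof}

\section{The proof of Theorem \ref{main}}
Recall that $s\asymp\delta$. We first examine the data. By \eqref{init} and \eqref{strauss}, we have $\rho_0=Q_0(r-R_0)+O(s^{3/8})$ for $r\ge R_0/32$. Hence \eqref{mod} has a solution at $t=0$ with
$$|Z(0)-R_0|\lesssim s^{3/8},\qquad|R(0)-R_0|\lesssim1+(s^{-5/4}/R_0)^{1/2}\lesssim s^{-1/8}.$$
When $R\asymp1/s$, formulas \eqref{ref} and \eqref{eb} give
$$\|\br-\delta-Q_0(r-Z)\|_{H^1}^2+\|\bu\|_{L^2}^2\lesssim s^2R^3\lesssim s^{-1}.$$
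The shift from $R_0$ to $Z(0)$ costs $CR_0^2s^{3/4}\lesssim s^{-5/4}$ in the squared $H^1$ norm. Since $\rho_0$ is valued in $\mathcal K$, we obtain
\begin{equation}\label{H0}
H(0)\lesssim s^{-5/4}=o(1)\,s^{1/3}R_0^{5/3}.
\end{equation}
So the inequalities \eqref{boot} are strict at $t=0$.

\medskip
\emph{The growth law.} Let $[0,T]$, with $T\le T_*$, be a bounded interval on which $\frac12\le R/\cR\le2$ and the last three inequalities of \eqref{boot} hold. The first inequality of \eqref{boot} then holds as well. If $R_0>R_c$, then $\dot\cR\asymp s$. If $R_0<R_c$, then $\cR\asymp1/s$ and $T_*\lesssim s^{-2}$. In both cases
$$\int_0^tR^{-2}dt'\lesssim1,\qquad\int_0^ts^{4/3}R^{2/3}dt'\lesssim s^{1/3}\cR(t)^{5/3}.$$
Proposition \ref{energy}, \eqref{H0} and Gronwall's lemma yield
\begin{equation}\label{closed}
H(t)+\int_0^tR^2m^2dt'\le o(1)\,s^{1/3}\cR(t)^{5/3}.
\end{equation}

The time interval on which $\cR\in[2^n,2^{n+1}]$ has length $O(2^n/s)$. By \eqref{closed} and the Cauchy-Schwarz inequality, the integral of $m$ over it is $O((2^n/s)^{1/3})$. Summing over $n$ gives
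$$\int_0^tm\,dt'\lesssim(\cR(t)/s)^{1/3}.$$
On the other hand, \eqref{law} and Lemma \ref{modul} give
$$\Big|\frac d{dt}(R-\cR)\Big|\lesssim\cR^{-2}|R-\cR|+m .$$
Applying Gronwall's lemma again, and using \eqref{c2}, we deduce
\begin{equation}\label{radii}
|R-\cR|+|Z-R|\lesssim(\cR/s)^{1/3}\lesssim s^{1/3}\cR .
\end{equation}
By \eqref{c1}, we also have $\sup_{r\ge R/16}|w|\lesssim s^{1/3}$.

Thus all the assumed inequalities are strictly improved. The quantities involved are continuous in time, and the implicit function theorem continues the solution of \eqref{mod}. Therefore the estimates hold up to $T_*$, and at $T_*$ itself when it is finite. This proves \eqref{track}.

\medskip
\emph{Growth.} Let $R_0>R_c$, and allow the constants to depend on $\delta$. We have $\cR=st+O(\log t)$. So \eqref{radii} and \eqref{closed} give
$$Z=st+O(t^{1/3}),\qquad\tau=t+O(t^{1/3}),\qquad H\lesssim t^{5/3}.$$
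The profile $(\rho_e,u_e)$ is Lipschitz. Hence \eqref{ref} shows that, for large $t$,
$$(\br,\bu)=(\rho_E,u_E)(r/t)+O(t^{-2/3})\quad\hbox{if }|r-st|\ge C_\delta t^{1/3}.$$
The error is exponentially small for $r\ge2c^*t$. Likewise, $\br=Q(r-Z)+O(t^{-1/2})$ if $|r-st|\le t^{1/2}$. The shell $|r-st|\le C_\delta t^{1/3}$ has volume $O(t^{7/3})$. Combining these facts with \eqref{c1} proves \eqref{g1}-\eqref{g3}.

\medskip
\emph{Evaporation.} Let $R_0<R_c$, so that $R\asymp1/s$ on $[0,T_*]$. We have
$$E-\cE=E(\br,\bu)+\int\Big(\rho v\bu+\frac12w\bu^2+\big(W'(\br)-W'(\rho^*)\big)w+\br_rw_r\Big)dx .$$
By Lemma \ref{coer}, the integral is $O(R\sqrt H)=o(1)R^2$. In $E(\br,\bu)$, the interface contributes $(4\pi\sigma+o(1))R^2$, the liquid contributes a negative amount, and the vapor contributes $O(s^2R^3)$. Evaluating \eqref{H} at $T_*$ and using Definition \ref{def}(c), we find
\begin{equation}\label{low}
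E(t)\le5\pi\sigma\alpha^2R_c^2\quad\hbox{for almost every }t\ge T_* .
\end{equation}

Fix $\rho_g<\rho_1<\rho_2=\frac12(\rho_g+\rho_l)$. Let $\vartheta$ be the continuous function that equals $0$ below $\rho_1$, equals $1$ above $\rho_2$, and is affine in between. The function $V(t)=\int\vartheta(\rho)^{3/2}dx$ is continuous. The density $W(\rho|\rho^*)$ is nonnegative for $\rho\le\rho_2$. It is bounded below by a positive constant on $[\rho_1,\rho_2]$, and by $-C\delta$ everywhere. The Sobolev inequality $\|f\|_{L^{3/2}}\lesssim\|\nabla f\|_{L^1}$ then gives
$$E(t)\ge c_1V(t)^{2/3}-C_1V(t)/R_c,$$
where $c_1$ and $C_1$ do not depend on $\alpha$. Moreover, $V(T_*)\le\frac{4\pi}3(2\alpha R_c)^3$. If $\alpha_0$ is small, \eqref{low} and the continuity of $V$ prevent $V^{1/3}$ from ever reaching $c_1R_c/(2C_1)$. Hence $\frac12c_1V^{2/3}\le5\pi\sigma\alpha^2R_c^2$ for all $t\ge T_*$. This is \eqref{evap}, and the proof of Theorem \ref{main} is finished. \hfill$\square$

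\section{The proof of Theorem \ref{exist}}
We first solve a problem on the annulus $A_n=\{1/n<|x|<n\}$, with the potential $W_n=W+B_n$. Here $B_n\ge0$ is smooth, and $\int\sqrt{B_n}\,d\rho$ diverges at both ends of $I$. We also require $B_n$ to vanish on a compact interval that contains the range of $\rho_0$ in its interior and increases to $I$ as $n\to\infty$.

\medskip
\emph{Galerkin scheme.} Let $X_N$ be the span of the first $N$ radial Neumann eigenfunctions of the Laplacian on $A_n$. We seek $\rho\in X_N$ and $\rho u\in\nabla X_N$ that solve the first equation of \eqref{rad} exactly. The second equation, with $W_n$ in place of $W$, is imposed against all test functions in $\nabla X_N$. The data are the projections of $\rho_0$ and $\rho_0u_0$. This is a regular system of ordinary differential equations as long as $\rho$ is valued in $I$.

Testing with $\rho u$ gives the energy identity. To obtain a coercive energy, choose $\psi=\psi_0^2$ with $\psi_0\in C_c^\infty(I\setminus\{\rho^*\})$, such that
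$$\widetilde W\triangleq W(\cdot|\rho^*)+\psi\gtrsim\min(|\rho-\rho^*|,|\rho-\rho^*|^2).$$
Since $|\psi-\rho\psi'|^2\lesssim\psi\lesssim\widetilde W$, we have
$$\frac d{dt}\int\psi(\rho)\,dx=\int(\psi-\rho\psi')\div u\,dx\le\frac\nu2\|\div u\|_{L^2}^2+C\int\widetilde W(\rho)\,dx .$$
Hence, uniformly in $n$ and in large $N$,
\begin{equation}\label{unif}
\int_{A_n}\big(\rho u^2+\rho_r^2+\widetilde W(\rho)+B_n(\rho)\big)dx+\int_0^t\|\nabla u\|_{L^2}^2dt'\le Ce^{Ct}.
\end{equation}
This bounds $\int\sqrt{B_n(\rho)}\,|\rho_r|\,dr$, and the mean of $\rho$ is conserved. So, on bounded time intervals, $\rho$ stays in a compact subset of $I$ that does not depend on $N$. The Galerkin solutions are therefore global.

\medskip
\emph{Second derivatives.} Consider a bounded rectangle in $(t,r)$, away from $r=0$, on which $\rho$ stays in a compact subset of $I$. Test the velocity equation with $\varphi^2\rho_r$, where $\varphi(r)$ is a cutoff function. We have $\|\rho_t\|_{L^2}\lesssim\|u\|_{H^1}$ there, and
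$$\int\varphi^2\rho_r^4\lesssim\|\varphi\rho_r\|_{L^\infty}^2\lesssim1+\|\varphi\rho_{rr}\|_{L^2}.$$
After one integration by parts in each term, we obtain
\begin{equation}\label{H2}
\frac d{dt}\int\varphi^2u\rho_r\,dx+c_0\int\varphi^2\rho_{rr}^2\,dx\le C\big(1+\|\nabla u\|_{L^2}^2\big).
\end{equation}
The constants depend only on the rectangle, the compact set, the potential on that set, and the bound \eqref{unif}.

For the Galerkin solutions, the choice $\varphi=1$ on $A_n$ is admissible. It bounds $\rho$ in $L_t^2H^2$. The projection of $u$ on $\nabla X_N$ is then bounded in $L^2_tH_0^1$, and its time derivative is bounded in $L_t^2H^{-1}$. By the Aubin-Lions lemma, along a subsequence $N\to\infty$, the densities converge uniformly and in $L_t^2H^1$, and the velocities converge in $L^2_tL^2$. The limit $(\rho_n,u_n)$ solves \eqref{rad} on $A_n$ with the potential $W_n$. It satisfies \eqref{unif} and the energy inequality.

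\medskip
\emph{The limit $n\to\infty$.} Extend $u_n$ by zero. By \eqref{unif} and the mass equation, a subsequence of $\rho_n$ converges to some $\rho$, locally uniformly in $\{r>0\}$. The velocities converge weakly in $L^2_{loc}\dot H^1$. On bounded time intervals, \eqref{unif} also gives $|\rho_n-\rho^*|\lesssim r^{-1/2}$. Hence the mass equation passes to the limit on all of $\R^3$, and (a) holds.

On a compact rectangle in $\Omega$, we have $B_n(\rho_n)=0$ for large $n$. Estimate \eqref{H2} is then uniform in $n$, and the same compactness argument gives (b).

The functions $\psi(\rho_n)$ are bounded and, locally in time, supported in a fixed ball. So $\int\psi(\rho_n)dx\to\int\psi(\rho)dx$. The remaining terms of the energy, with $\widetilde W$ in place of $W(\cdot|\rho^*)$, are nonnegative and lower semicontinuous. This gives (c).

\medskip
\emph{The second assertion.} Suppose that $\int\sqrt W$ diverges at both ends of $I$. The local bound on $\int\sqrt{W(\rho)}\,|\rho_r|\,dr$ then shows that $\Omega=\{r>0\}$. Write the capillary force as
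$$\rho\nabla\Delta\rho=\nabla\div(\rho\nabla\rho)-\tfrac12\nabla|\nabla\rho|^2-\div(\nabla\rho\otimes\nabla\rho).$$
By symmetry, it suffices to use radial test fields, and these vanish at the origin. Cutting off such a field on a ball of radius $\epsilon$ changes the weak formulation by at most a constant times the integral over that ball of
$$\rho|u|+\rho u^2+|P(\rho)|+|\nabla u|+|\nabla\rho|^2+\rho|\nabla\rho|/|x| .$$
This function is locally integrable, by $|P|\le C(1+W)$ and Hardy's inequality. Letting $\epsilon\to0$ shows that the momentum equation holds across the origin. \hfill$\square$

\end{document}
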